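# Feature learning in deep Bayesian neural networks under Gaussian priors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit of the posterior mean in a nonlinear neural network of any fixed depth with independent Gaussian weights, as the sample size $n$, input dimension $d$ and width $m$ grow with $n$ of order $(md)^{1/2}$. The limit is the polynomial fit of the infinite-width Gaussian process plus the solution of an explicit lasso problem. This gives the exact threshold for feature learning, whose dependence on depth we work out for odd and for centred rectified linear activations.

## 1. Introduction

Suppose that $y_i=g(x_i)+\varepsilon_i$ for $i=1,\ldots,n$, where the $x_i$ are independent and uniform on the sphere of radius $\sqrt d$ in $\mathbb R^d$, and $g$ depends on $p$ unknown directions. The data are fitted under a $N\{f(x_i),\sigma^2\}$ likelihood, with $\sigma^2>0$ fixed, by the network
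$$h_0(x)=d^{-1/2}x,\qquad h_\ell(x)=m^{-1/2}\phi\{W_\ell^{T}h_{\ell-1}(x)\}\quad(\ell=1,\ldots,L),\qquad f(x)=\theta_0+\theta^{T}h_L(x).$$
Each hidden layer has $m$ units, and all entries of $W=(W_1,\ldots,W_L)$, $\theta_0$ and $\theta$ have independent standard normal priors. By rotation invariance, we take $g$ to be a function of the first $p$ coordinates.

When $m\to\infty$ with the data fixed, the prior and the posterior converge to those of a Gaussian process (Neal, 1996; Matthews et al., 2018; Hron et al., 2020). This limit cannot discover the relevant directions. For $n$ between $d^k$ and $d^{k+1}$ it recovers only the projection of $g$ on polynomials of degree $k$, however small $p$ is (Ghorbani et al., 2021). It is therefore important to know when the posterior of a finite network leaves this limit, and what it learns instead.

For deep nonlinear networks the available answers come mainly from statistical physics. They include kernel renormalization when $n$ is proportional to $m$ (Li & Sompolinsky, 2021; Pacelli et al., 2023) and the specialization of individual units (van Meegen & Sompolinsky, 2025). Closest to our work, Rubin et al. (2025) bound sample complexity through the prior probability of alignment with the target. They predict that the number of specialized units scales as $(m/d)^{1/2}$, and treat depth by heuristic propagation rules whose proof they leave open. A recent replica calculation (arXiv:2612.35680) finds a few such units in shallow networks and lists deep networks as an open direction. Rigorous exact results cover deep linear networks (Hanin & Zlokapa, 2023) and large deviations for a fixed training set (Papagiannouli et al., 2026).

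We find the limiting posterior mean for every fixed depth, every square-integrable $g$ and a broad class of centred activations, when $n/(md)^{1/2}$ has a positive limit. To our knowledge this is the first proved exact description of feature learning in a deep nonlinear network under the standard prior and a growing sample. The target is fixed, not drawn from the prior.

## 2. The Limiting Posterior Mean

Let $Z\sim N(0,1)$, let $c_j$ be the coefficients of $\phi$ in the orthonormal Hermite basis, and put $R(t)=\sum_jc_j^2t^j$. Let $R_\ell$ be the $\ell$-fold composition of $R$, with $R_0(t)=t$, and let $a_\ell$ and $b_\ell$ be its coefficients of $t$ and $t^2$. Write $R_L(t)=\sum_j\kappa_jt^j$. Let $\gamma$ be the standard normal law on $\mathbb R^p$. With $p$, $L$, $g$, $\phi$ and the error law fixed, we assume as $d\to\infty$:

(A1) $\log n/\log d$ has a limit in $(k,k+1)$ for an integer $k\ge1$;

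(A2) $n/(md)^{1/2}\to\alpha\in(0,\infty)$;

(A3) $g\in L^2(\gamma)$, and the errors are independent and identically distributed, independent of the inputs, with mean zero and variance $\sigma_0^2<\infty$;

(A4) $\phi(t)=\phi_0(t)+c|t|$ with $c\in\mathbb R$ and $\phi_0'$ bounded and Lipschitz, $E\phi(Z)=0$ and $E\phi(Z)^2=1$;

(A5) $\kappa_j>0$ for $1\le j\le k$; if $\phi$ and $g$ are both odd, this is needed only for odd $j$.

Inner products and norms of functions refer to $L^2(\gamma)$. Write $f_\le$ for the projection of $f$ on polynomials of degree at most $k$, and $f_>=f-f_\le$. Put $\kappa=\sum_{j>k}\kappa_j$ and $\nu=\sigma^2+\kappa$.

For $s\in\mathbb R^p$, $\beta\in\mathbb R$ and $\tau>0$, define an *atom* of layer $\ell$ and its *cost* by
$$\psi(z)=E\phi\{a^{1/2}s^Tz+b^{1/2}\beta+(1-a+a\tau)^{1/2}Z\},\qquad J=|s|^2+\beta^2+\tau-1-\log\tau,\tag{1}$$
where $(a,b)=(a_{\ell-1},b_{\ell-1})$. Let $\mathcal D=\mathcal D_L$ be the closed convex hull of the functions $\pm c_1^{L-\ell}\psi_>/\sqrt J$, over $1\le\ell\le L$ and all atoms with $J>0$. It is bounded because $\|\psi_>\|\le C|s|$. With $\|h\|_{\mathcal D}=\inf\{t>0:h\in t\mathcal D\}$, define
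$$f_\alpha=\arg\min_{f\in L^2(\gamma)}\left\{\frac{\|g-f\|^2+\sigma_0^2}{2\nu}+\frac{\|f_>\|_{\mathcal D}}{\alpha}\right\},\tag{2}$$
and let $F$ be the minimum. This is a lasso over a continuous dictionary, akin to the convex networks of Bach (2017). Its unique solution is characterized by the following conditions on $r=(g-f_\alpha)/\nu$:
$$r_\le=0,\qquad \alpha\langle r,h\rangle\le1\quad(h\in\mathcal D),\qquad \alpha\langle r,f_\alpha\rangle=\|(f_\alpha)_>\|_{\mathcal D}.\tag{3}$$

Let $\Pi$ be the prior of $W$ and $f_W$ the posterior mean of $f$ given $W$. Let $K$ be the Gram matrix of $h_L(x_1),\ldots,h_L(x_n)$. The posterior of $W$ has $\Pi$-density proportional to $e^{-Q-\Lambda}$, where
$$Q=q(K,y)=\tfrac12y^T(K+11^T+\sigma^2I)^{-1}y,\qquad \Lambda=\tfrac12\log\det\{I+(K+11^T)/\sigma^2\}.$$
Let $x_{n+1},\ldots,x_{2n}$ be independent test inputs from the same sphere. Following Schwartz (1965), we pair an exponential bound for a numerator with a prior mass bound for the denominator. Here the two exponents match.

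**Lemma 1.** *Under (A1)–(A5) there is a constant $C$ with the following property. Fix $t\in(0,1)$ and $M>0$, and let $u\in[-t,t]^n$ depend arbitrarily on the data and test inputs. With probability tending to one there is a set $\Omega$ such that $\Pi(\Omega^c)\le e^{-Mn}$ and*
$$\int_\Omega\exp\Big\{\sum_{i=1}^nu_i(f_W-f_\alpha)(x_{n+i})-Q\Big\}\,d\Pi\le\exp(-nF+Ct^2n).$$

**Lemma 2.** *Under (A1)–(A5), for every $\eta>0$, $\int e^{-Q}d\Pi\ge e^{-n(F+\eta)}$ with probability tending to one.*

**Theorem 1.** *Under (A1)–(A5), the posterior mean $\hat f$ satisfies*
$$\frac1n\sum_{i=n+1}^{2n}|\hat f(x_i)-f_\alpha(x_i)|\to0$$
*in probability. In particular, $\hat f(x)-f_\alpha(x)\to0$ in probability at a new input $x$.*

By (3), the threshold for feature learning is
$$\alpha_c=\nu\Big/\sup_{h\in\mathcal D}\langle g,h\rangle .$$
If $\alpha\le\alpha_c$, then $f_\alpha=g_\le$, the Gaussian process prediction. If $\alpha>\alpha_c$, then $f_\alpha\ne g_\le$, and comparing objective values in (2) gives $\|g-f_\alpha\|<\|g_>\|$. We now specialize to two classes of activations.

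### 2.1. Odd Activations

This class includes the normalized hyperbolic tangent and error function.

**Theorem 2.** *If $\phi$ is odd and $c_1\neq0$, then $\mathcal D_L=|c_1|^{L-1}\mathcal D_1$. Hence $f_\alpha$ minimizes*
$$\tfrac12\|g-f\|^2+\frac{\nu}{\alpha|c_1|^{L-1}}\|f_>\|_{\mathcal D_1},$$
*and $\|g-f_\alpha\|$ is nondecreasing in $L$.*

Since $|c_1|<1$ for nonlinear $\phi$, the threshold grows exponentially with depth.

### 2.2. Rectified Linear Activation

Let $\phi(t)=\{t_+-(2\pi)^{-1/2}\}\{1/2-1/(2\pi)\}^{-1/2}$. Then $c_1^2=\pi/(2\pi-2)$, and for $j\ge2$ the coefficient $c_j$ is nonzero exactly when $j$ is even. Thus (A5) holds for $k\le2$ if $L=1$, and for every $k$ if $L\ge2$.

**Theorem 3.** *For this activation the following hold.*

*(i) If $p=1$ and $g=\vartheta\phi$ with $\vartheta>0$, then*
$$f_\alpha=\vartheta\phi_\le+\Big(\vartheta-\frac{\nu}{\alpha c_1^{L-1}\|\phi_>\|^2}\Big)_+\phi_> .$$

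*(ii) If $L\ge2$, then $\|g-f_\alpha\|\to0$ as $\alpha\to\infty$ for every $g$. If $L=1$, then $(f_\alpha)_>$ is even for every $g$ and $\alpha$.*

Thus Gaussian priors on the weights produce exact soft thresholding of a single neuron. Depth raises this threshold. It also enlarges the dictionary, because the term $b^{1/2}\beta$ in (1) gives later layers an effective bias.

## 3. Final Remarks

The proof of Lemma 2 changes the law of only $O(n/d)=O\{(m/d)^{1/2}\}$ units, which agrees with the scaling predicted by Rubin et al. (2025). Lemma 1 shows that no other use of the hidden layers does better at the exponential scale. In particular, composing learned features gives no gain at this sample size, and the penalty in (2) involves only ridge functions whatever the depth.

The centring in (A4) matters. Without it, or with hidden biases of order one, the kernels have an eigenvalue of order $n$ and our estimates do not apply. We also do not treat integer values of $\lim\log n/\log d$, or width proportional to $n$. Theorem 1 gives convergence in absolute error, and we do not claim convergence in mean square.

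## 4. Technical Details

Put $N=2n$ and $B=(n/d)^{1/2}$. Then $B$ grows as a power of $d$, $B^2=o(n)$, $d=o(n)$ and $m\asymp nB^2=n^2/d$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\circ$ for the entrywise product. We use Schur's bound $\|A\circ S\|\le\|A\|\max_iS_{ii}$ for $S\succeq0$. Gaussian concentration and isoperimetry are used as in Ledoux (2001). Functions are identified with their vectors of values at the inputs.

Let $H_\ell$ have rows $h_\ell(x_i)^T$ for $i\le N$, and let $X=d^{1/2}H_0$. Define
$$K_\ell=H_\ell H_\ell^T,\qquad G=K_0,\qquad \bar K_\ell=R_\ell(G),\qquad K_\ell^\circ=a_\ell G+b_\ell11^T/d,$$
where $R_\ell$ acts entrywise. Put $T(K)=E\phi(z)\phi(z)^T$ for $z\sim N(0,K)$. Given the first $\ell$ layers, $K_{\ell+1}$ is an average of $m$ independent copies of $\phi(z)\phi(z)^T$ with $z\sim N(0,K_\ell)$.

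Let $P$ be the uniform law on the sphere, and $P_n$ and $P_n'$ the empirical laws of the training and test inputs. Let $\mathcal P$ be the polynomials on $\mathbb R^d$ of degree at most $k$. Hypercontractivity (Beckner, 1992) gives $(P\pi^2)^{1/2}\le CP|\pi|$ for $\pi\in\mathcal P$.

Call a sequence $v\in\mathbb R^N$ *balanced* if $\max_i|v_i|=O(1)$ and $v^T\pi=0$ for all $\pi\in\mathcal P$. Let $\mathcal F$ be the convex hull of the functions $\chi(w^Tx)$ with $|w|=1$, $\chi$ 1-Lipschitz and $|\chi(0)|\le1$. Put $\mathcal H=\mathcal F+\{\pi\in\mathcal P:P\pi^2\le1\}$.

We first prove four auxiliary lemmas.

**Lemma 3.** *The following hold in probability.*

*(a) We have $\max_{i\ne i'}|G_{ii'}|\le d^{-1/3}$, $\|G\|=O(B^2)$ and $\|G\circ G-11^T/d\|=o(B^2)$. Uniformly in $j>k$, $\|G^{\circ j}-G_j-I\|\to0$ for matrices $G_j\succeq0$ that annihilate balanced vectors.*

*(b) Uniformly in $h\in\mathcal H$, both $P_n|h|$ and $P_n'|h|$ equal $P|h|+o(1)$. Also $P_n(\omega h)=E(\omega h)+o(1)$ uniformly, if $\omega$ is a fixed function of the first $p$ coordinates and the error, square integrable under $\gamma$ and the error law.*

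*(c) For $f\in L^2(\gamma)$, the $L^2(P)$ norm of the projection of $f$ on $\mathcal P$ tends to $\|f_\le\|$. For Lipschitz $\chi$, uniformly in $w=(w',w'')\in\mathbb R^p\times\mathbb R^{d-p}$ and $\beta$,*
$$P\{f\chi(w^Tx+\beta)\}=\int f(z)E\chi(w'^Tz+|w''|Z+\beta)\,d\gamma(z)+o(1)(1+|w|+|\beta|).$$

*Proof.* (a) The entry bound is concentration on the sphere. Let $U_j$ be the degree-$j$ Gegenbauer polynomial, normalized to equal one at one, applied entrywise to $G$. It is the Gram matrix of $N$ independent isotropic unit vectors in a space of dimension of order $d^j$. The matrix Chernoff inequality (Tropp, 2012) gives $\|U_j\|=O(n/d^j+\log n)$. Now use $G=U_1$ and $G\circ G=11^T/d+(1-1/d)U_2$.

Ghorbani et al. (2021) prove that $\|U_j-I\|\to0$ in probability when $j$ is fixed and $N\le d^{j-\epsilon}$ for some $\epsilon>0$. The matrix $G^{\circ j}$ is a convex combination of $U_0,\ldots,U_j$ in which the weight of $U_j$ tends to one. This proves the last claim for fixed $j$, with $G_j$ the part involving $U_0,\ldots,U_k$. For $j\ge3(k+1)$ it follows uniformly from the entry bound, with $G_j=0$.

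(b) By symmetrization and contraction (Ledoux & Talagrand, 1991), it suffices to show that the Rademacher average of $\omega\mathcal H$ tends to zero, including for $\omega=1$. The squares of an orthonormal basis of $\mathcal P$ sum to a constant, so the polynomials contribute $O\{(d^k/n)^{1/2}\}$. A single $\chi$ contributes $O\{(d/n)^{1/2}\}$, by contraction.

The admissible $\chi$ have finite uniform nets on any interval $[-A,A]$. The error outside this interval is at most a constant times $\sup_wP_n\{|\omega||w^Tx|1(|w^Tx|>A)\}$. This is small for large $A$, since $\sup_wP_n(w^Tx)^2\le\|G\|/B^2$ and $\omega^2$ is uniformly integrable.

(c) The law of the first $p$ coordinates has a uniformly bounded $\gamma$-density that tends to one. Given these coordinates, any unit linear combination of the others converges to $Z$ in Wasserstein distance. Dominated convergence gives the display. By symmetry the projection of $f$ on $\mathcal P$ is a polynomial in the first $p$ coordinates, so its convergence follows from that of finitely many moments. ∎

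Convergence in probability can be checked along subsequences. Except where stated, we therefore treat the data as a fixed sequence satisfying Lemma 3 and the laws of large numbers used below. By (a), for balanced $v$ and uniformly in $j$,
$$v^TG^{\circ j}v=O(n),\qquad v^T\bar K_Lv=\kappa|v|^2+o(n),\qquad \bar K_L\succeq\sum_{j\le k}\kappa_jG^{\circ j}+\{\kappa-o(1)\}I.\tag{4}$$

Call a sequence $K\succeq0$ *$\ell$-regular* if the entries of $K-I$ tend to zero uniformly and $\|K-K_\ell^\circ\|=o(B^2)$. An estimate valid for every regular sequence holds uniformly over any family obeying common bounds in this definition.

**Lemma 4.** *Let $K$ be $\ell$-regular, $z\sim N(0,K)$ and $(a,b)=(a_\ell,b_\ell)$. Let $\chi$ be measurable and of polynomial growth, with Hermite coefficients $\chi_j$.*

*(a) In operator norm, $\operatorname{cov}\chi(z)=\chi_1^2K_\ell^\circ+\chi_2^2a^211^T/d+o(B^2)$.*

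*(b) For balanced $v$, both $\operatorname{var}\{v^T\chi(z)\}$ and $E|K^{1/2}\{v\circ\chi(z)\}|^2$ are $o(m)$.*

*(c) We can write $z=(A+A')\xi+\zeta$, where $A=d^{-1/2}(a^{1/2}X,\ b^{1/2}1)$, $\|A'\|=o(B)$ and $\xi\sim N(0,I_{d+1})$. The vector $\zeta$ is centred Gaussian and independent of $\xi$, with $\|\operatorname{cov}\zeta\|=o(B^2)$ and $\sum_i|\operatorname{var}\zeta_i-(1-a)|=o(n)$.*

*Proof.* Schur's bound and Lemma 3(a) show that $K\circ K$ and $K\circ K_\ell^\circ$ both equal $a^211^T/d+o(B^2)$.

(a) Expand the covariance by Mehler's formula. The variances tend to one uniformly, so the terms of degrees one and two give $\chi_1^2K+\chi_2^2K\circ K+o(B^2)$. The remaining terms have absolute row sums at most $C+C\sum_{i'\ne i}|K_{ii'}|^3$. This is $o(B^2)$, because $\sum_{i'}K_{ii'}^2\le\|K\|K_{ii}$.

(b) The variance bound follows from (a), since $Gv=0$ and $1^Tv=0$. The second quantity equals
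$$(v\circ\mu)^TK(v\circ\mu)+v^T\{K\circ\operatorname{cov}\chi(z)\}v,$$
where $\mu_i=E\chi(z_i)=\chi_0+o(1)$ uniformly. The first term is $o(m)$ because $v^TKv=o(m)$ and $\|K\|=O(B^2)$. By (a) and Schur's bound, the matrix in the second term is a multiple of $11^T$ plus $o(B^2)$.

(c) Write $A=(K_\ell^\circ)^{1/2}O$ with $O^TO=I_{d+1}$, and $z=K^{1/2}w$ with $w\sim N(0,I_N)$. Take $\xi=O^Tw$, $A'=K^{1/2}O-A$ and $\zeta=K^{1/2}(I-OO^T)w$. The operator bounds follow from $(K_\ell^\circ)^{1/2}(I-OO^T)=0$ and $\|K^{1/2}-(K_\ell^\circ)^{1/2}\|\le\|K-K_\ell^\circ\|^{1/2}$. The variance claim follows because the rows of $A$ have squared length $a+b/d$ and $\|A'\|_F^2=o(n)$. ∎

**Lemma 5.** *Fix $M,\eta>0$ and a balanced $v$, and let $\Lambda_n$ be a prior median of $\Lambda$. For large $n$ there is a set $\Omega$ with $\Pi(\Omega^c)\le e^{-Mn}$ on which the following hold uniformly for $0\le\ell\le L$: $K_\ell$ is $\ell$-regular, $\Lambda=\Lambda_n+o(n)$, $v^TK_\ell v=O(n)$, and*
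$$v^T\{T(K_\ell)-c_1^2K_\ell\}v\le v^T(\bar K_{\ell+1}-c_1^2\bar K_\ell)v+\eta n.\tag{5}$$

*Proof.* Put $D_\ell=K_\ell-\bar K_\ell$ and let $\delta_\ell$ be its diagonal. We discard finitely many sets, each of probability at most $e^{-M'n}$ with $M'$ as large as required.

*Typical networks.* On $2\times2$ matrices, $T$ grows at most linearly and is smooth near the identity. The $2\times2$ principal submatrices of $\bar K_\ell$ tend to the identity, so first- and second-order Taylor bounds for $T$ about them hold globally. Induction on $\ell$, with the Marcinkiewicz–Zygmund inequality for the sampling errors, gives for each fixed $j\ge 2$
$$E|(D_\ell)_{ii'}|^j\le C_jm^{-j/2},\qquad |E(D_\ell)_{ii'}|\le C/m.\tag{6}$$
With probability tending to one, therefore, the entries of $D_\ell$ vanish uniformly, $|\delta_\ell|\le1$ and $\|D_\ell\|_F^2=o(n)$.

Suppose also that $K_\ell$ is regular, as $K_0$ is. Then $|E\phi(z)|\le C|\delta_\ell|$ by (A4), so Lemma 4(a) gives $T(K_\ell)=K_{\ell+1}^\circ+o(B^2)$. The vector $\phi(z)$ has sub-Gaussian norm $O(B)$. Bernstein's inequality and a net then give $\|K_{\ell+1}-T(K_\ell)\|=O\{B^2(N/m)^{1/2}\}$ with probability tending to one, so $K_{\ell+1}$ is regular.

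Let $\mathcal S_0$ be a set of probability tending to one on which all these properties hold and $\|W_\ell\|\le3\sqrt m$ for every $\ell$.

*Exponentially likely networks.* Let $\mathcal S\subset\mathcal S_0$ have probability bounded away from zero. By Gaussian isoperimetry, outside a set of probability $e^{-M'n}$, each $W$ lies within Euclidean distance $C\sqrt n$ of some $\tilde W\in\mathcal S$. Since $\phi$ is Lipschitz, $\Xi_\ell=H_\ell-\tilde H_\ell$ satisfies
$$\|\Xi_\ell\|_F\le C\|\Xi_{\ell-1}\|_F+CB(n/m)^{1/2}.$$
Each row satisfies the same inequality without the factor $B$. Thus $\|\Xi_\ell\|_F=O(1)$, its rows vanish uniformly, and $\|K_\ell-\tilde K_\ell\|_F=O(B)$. It follows that $K_\ell$ is regular and
$$|\delta_\ell|=O(1),\qquad \|D_\ell\|_F^2=o(n).\tag{7}$$

We use this argument with several choices of $\mathcal S$. First, $\Lambda$ is a sum of Lipschitz functions of $n$ singular values, so $|\Lambda-\tilde\Lambda|\le C\sqrt n\|\Xi_L\|_F$. Requiring $\tilde\Lambda\le\Lambda_n$, and then $\tilde\Lambda\ge\Lambda_n$, proves the claim about $\Lambda$.

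Second, (4) and (6) give $Ev^TK_\ell v=O(n)$. We may therefore require $v^T\tilde K_\ell v=O(n)$, and then $|H_\ell^Tv|=O(\sqrt n)$.

Third, write $R'\{R_\ell(t)\}-c_1^2=\sum_{j\ge1}p_jt^j$, where $p_j\ge0$, and put
$$\Sigma=(vv^T)\circ\sum_{j=1}^{3(k+1)}p_jG^{\circ j}.$$
Then $\Sigma\succeq0$, $\|\Sigma\|=O(B^2)$ and $\operatorname{tr}(\Sigma\bar K_\ell)=O(n)$, while (6) gives $E\operatorname{tr}(\Sigma D_\ell)=O(d)$. By Markov's inequality for $\operatorname{tr}(\Sigma K_\ell)$, the event $\operatorname{tr}(\Sigma D_\ell)\le\eta n/4$ has probability bounded away from zero. Requiring it in $\mathcal S$, and using $\|\Sigma^{1/2}\Xi_\ell\|_F=O(B)$, we obtain
$$\operatorname{tr}(\Sigma D_\ell)\le\eta n/3.\tag{8}$$

*The diagonal.* Condition on a regular $K_\ell$ satisfying (7), and let $Y=\sum_iv_i\phi(z_i)^2$ with $z=K_\ell^{1/2}w$. Expanding in the variances gives $|EY|\le C|v^T\delta_\ell|+O(1)$, and Lemma 4(b) gives $\operatorname{var}Y=o(m)$. Since $|\nabla_wY|\le CB|\phi(z)|$, the Gaussian inequality $\|Y-EY\|_{L^j}\le C\sqrt j\,\|\nabla Y\|_{L^j}$ gives $\|Y-EY\|_{L^j}\le Cj\sqrt m$.

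Let $\lambda=M''\sqrt n/m$ with $M''$ fixed, so that $\lambda=o(m^{-1/2})$. By Cauchy–Schwarz,
$$\log Ee^{\pm\lambda(Y-EY)}\le\lambda^2E\{(Y-EY)^2e^{\lambda|Y-EY|}\}=o(\lambda^2m).$$
Now $v^T\delta_{\ell+1}$ is an average of $m$ copies of $Y$. It therefore deviates from $EY$ by more than $\eta'\sqrt n$ with probability at most $2\exp\{-M''\eta'n+o(n)\}$. Since $M''$ is arbitrary and $\delta_0=0$, we may assume that every $|v^T\delta_\ell|/\sqrt n$ is below any prescribed positive constant. For $\mu=E\phi(z)$ we have $|v^T\mu|\le C|v^T\delta_\ell|+O(1)$, so we may assume
$$(v^T\mu)^2\le\eta n/3.\tag{9}$$

*Expansion of the covariance.* Drop the index $\ell$ from $K$, $\bar K$, $D$ and $\delta$. For $i\ne i'$, the covariance of $\phi(z_i)$ and $\phi(z_{i'})$ is a smooth function of $(K_{ii},K_{i'i'},K_{ii'})$ near $(1,1,0)$. It vanishes when $K_{ii'}=0$, and equals $R(K_{ii'})$ at unit variances. Hence it equals
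$$R(\bar K_{ii'})+R'(\bar K_{ii'})D_{ii'}+\chi(G_{ii'})(\delta_i+\delta_{i'})+O\{D_{ii'}^2+|D_{ii'}|(|\delta_i|+|\delta_{i'}|)+|\bar K_{ii'}|(\delta_i^2+\delta_{i'}^2)\},$$
where $\chi$ is smooth and $\chi(0)=0$. Multiply by $v_iv_{i'}$ and sum.

By (7), the remainders contribute $o(n)$. Replacing the smooth functions of $G_{ii'}$ in the second and third terms by their Taylor polynomials of degree $3(k+1)$ changes each function by $O(1/n)$, and the sum by $o(n)$. The third term then contributes $O(B\sqrt n)=o(n)$, because $|G^{\circ j}v|^2\le\|G\|v^TG^{\circ j}v$. All corrections on the diagonal are $O(\sum_i|\delta_i|)=o(n)$. Thus
$$v^TT(K)v=(v^T\mu)^2+v^T\bar K_{\ell+1}v+c_1^2v^TDv+\operatorname{tr}(\Sigma D)+o(n),$$
and (8) and (9) give (5). ∎

**Lemma 6.** *Let $K$ be regular, $v$ balanced, and $\Phi=v^T\phi(z)$ with $z\sim N(0,K)$. Fix $\rho\in(0,1]$. If $E\Phi^2=O(n)$ and $\log E\exp\{\lambda\rho\Phi^2/(2m)\}=o(d)$ for some fixed $\lambda>1$, then*
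$$m\log E\exp\{\rho\Phi^2/(2m)\}\le\rho E\Phi^2/2+o(n).$$

*Proof.* Fix a small $\eta>0$; here $C$ does not depend on $\eta$. Write $\phi=\phi_1+\phi_2$, where $\phi_1'$ is bounded and Lipschitz, and $\phi_2$ is $C$-Lipschitz and vanishes outside $[-\eta^2,\eta^2]$. Write $\Phi=\Phi_1+\Phi_2$ accordingly, as functions of $w$ with $z=K^{1/2}w$.

The gradient of $\Phi_1$ is $C_\eta B^2$-Lipschitz. Lemma 4(b) gives $E|\nabla\Phi|=o(\sqrt m)$, and $E|\nabla\Phi_2|\le C\eta\sqrt m$ by the support of $\phi_2$. Hence $E|\nabla\Phi_1|\le C\eta\sqrt m$. For fixed $\eta'>0$, let $\mathcal S$ be the set where
$$\#\{i:|z_i|\le\eta^2\}\le C\eta^2n,\qquad|\nabla\Phi_1|\le C\eta\sqrt m,\qquad|\Phi_1-E\Phi_1|\le\eta'n.$$
Apply Gaussian concentration to a Lipschitz majorant of the count, to $|\nabla\Phi_1|$ and to $\Phi_1$. Since $n^2/m\asymp m/B^4\asymp d$, this gives $\operatorname{pr}(\mathcal S^c)\le e^{-cd}$ for some $c>0$.

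Between two points of $\mathcal S$ at distance $t$, $\Phi_2$ changes by at most $C\eta\sqrt m\,t$, since only $C\eta^2n$ coordinates contribute. The change in $\Phi_1$ is at most $C\eta\sqrt m\,t+\min(C_\eta B^2t^2,2\eta'n)$. With $\eta'=\eta^2/C_\eta$, it follows that $\Phi$ is $C\eta\sqrt m$-Lipschitz on $\mathcal S$.

Extend it from $\mathcal S$ to a function $\tilde\Phi$ on $\mathbb R^N$ with the same Lipschitz constant. The fourth moment of $\tilde\Phi$ is at most polynomial in $d$, so $E\tilde\Phi^2\le E\Phi^2+o(1)$.

For an $A$-Lipschitz function $Y$ of a standard normal vector and $0\le tA^2<1$, Aida et al. (1994) give $\log Ee^{tY^2/2}\le tEY^2/\{2(1-tA^2)\}$. Using this for $\tilde\Phi$, and Hölder's inequality on $\mathcal S^c$,
$$Ee^{\rho\Phi^2/(2m)}\le\exp\Big\{\frac{\rho E\tilde\Phi^2}{2m(1-C\eta^2)}\Big\}+\exp\{o(d)-c(1-1/\lambda)d\}.$$
The last term is $o(1/m)$. Take logarithms, multiply by $m$, and let $\eta\to0$. ∎

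*Proof of Lemma 1.* Put $\epsilon=t^2$, and let $\eta\in(0,\epsilon)$ be small in terms of $\epsilon$. In this proof $C$ does not depend on $t$, $\eta$ or $M$.

*The test vector.* Let $v_0\in\mathbb R^N$ have entries $\{y_i-f_\alpha(x_i)\}/\nu=r(x_i)+\varepsilon_i/\nu$ for $i\le n$, and zero otherwise. Truncate these entries at a fixed level that changes them by at most $\eta$ in root mean square. By (3), Lemma 3 and hypercontractivity, the inner product of the truncated vector with any $\pi\in\mathcal P$ is at most $C\eta nP_n|\pi|$. By the Hahn–Banach theorem, a correction of at most $C\eta$ in each training coordinate makes it orthogonal to $\mathcal P$. We obtain a balanced $v_1$, zero on the test inputs, with $|v_1-v_0|\le C\eta\sqrt n$.

Next, the minimax theorem gives
$$\min_{w\in[-2t,2t]^n}\ \sup_{h\in\mathcal F+\mathcal P}n^{-1}(w,u)^Th\le t\sup_{h\in\mathcal F+\mathcal P}(P_n'|h|-2P_n|h|).$$
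If $h$ has polynomial part $\pi$, the last bracket is at most $-P|h|+o(1)\{1+(P\pi^2)^{1/2}\}$ by Lemma 3(b). Also $P|h|\ge\max\{0,c(P\pi^2)^{1/2}-C\}$, so the right side is $o(1)$. Since $\mathcal P$ is a linear space, the minimizing vector $v_2=(w,u)$ is balanced, and $\sup_{h\in\mathcal F}|v_2^Th|=o(n)$. Set
$$v=(1-\epsilon)v_1+v_2 .$$

*One unit.* Let $K$ be $(\ell-1)$-regular and $\rho_\ell=c_1^{2(L-\ell)}$. We check the exponential moment condition of Lemma 6 with $\rho=\rho_\ell$.

Write $v=v'+v''$, where $v'=(1-\epsilon)v_0+v_2$ and $|v''|\le C\eta\sqrt n$. The variable $v''^T\phi(z)$ has mean $o(n)$ and a sub-Gaussian fluctuation with variance proxy $C\eta^2m$. For $v'^T\phi(z)$ use Lemma 4(c). Removing $A'\xi$ changes it by $o(\sqrt m)|\xi|$, and given $\xi$ its fluctuation has variance proxy $o(m)$. Hence, with $\chi(x)=E\phi\{x+(1-a)^{1/2}Z\}$,
$$\Phi=v'^T\chi(A\xi)+\Gamma+o(n)(1+|\xi|/\sqrt d),$$
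where $\Gamma$ is sub-Gaussian with variance proxy $C\eta^2m$.

Let $\psi$ and $J$ be given by (1) with
$$s=\xi_{1:p}/\sqrt d,\qquad \tau=|\xi_{p+1:d}|^2/d,\qquad \beta=\xi_{d+1}/\sqrt d.$$
The vector $\chi(A\xi)$ is $C(1+|\xi|/\sqrt d)$ times a member of $\mathcal F$. By Lemma 3(b) and (c) and the choice of $v_2$, uniformly in $\xi$,
$$v'^T\chi(A\xi)=(1-\epsilon)n\langle r,\psi\rangle+o(n)(1+|\xi|/\sqrt d).$$
Condition (3) gives $\alpha\rho_\ell^{1/2}|\langle r,\psi\rangle|\le\sqrt J$. Also $|\xi|^2/d\le C(1+J)$. By (A2), for large $n$,
$$(\rho_\ell/m)^{1/2}|\Phi|\le(1-\epsilon/2)(dJ)^{1/2}+|\Gamma|/\sqrt m+o(\sqrt d),$$
and therefore
$$\rho_\ell\Phi^2/m\le(1-\epsilon/2)dJ+4\Gamma^2/(\epsilon m)+o(d).$$
Direct integration against the normal and chi-squared densities gives $\log Ee^{\lambda'dJ/2}=o(d)$ for each $\lambda'\in(0,1)$. Hölder's inequality now yields the required condition, provided $\eta$ and $\lambda-1$ are small in terms of $\epsilon$.

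*All layers.* Take $\Omega$ from Lemma 5 and put $S_\ell=v^TK_\ell v$, so that $S_0=0$. By (4) and (5), on $\Omega$,
$$S_L=\sum_{\ell=1}^L\rho_\ell(S_\ell-c_1^2S_{\ell-1})\le\sum_{\ell=1}^L\rho_\ell\{S_\ell-v^TT(K_{\ell-1})v\}+\kappa|v|^2+L\eta n+o(n).$$
Let $\mathcal E_\ell$ be the event that $K_{\ell-1}$ obeys the regularity bounds and the bound $v^TT(K_{\ell-1})v=O(n)$ that hold on $\Omega$. It depends only on the first $\ell-1$ layers. On $\mathcal E_\ell$, Lemma 6 bounds the conditional expectation of $\exp[\rho_\ell\{S_\ell-v^TT(K_{\ell-1})v\}/2]$ by $e^{o(n)}$. Replace $1_\Omega$ by $\prod_\ell1_{\mathcal E_\ell}$ and integrate from the last layer to the first. This gives
$$\int_\Omega e^{S_L/2}d\Pi\le\exp(\kappa|v|^2/2+L\eta n).\tag{10}$$

*Duality.* We have
$$Q=\min_{\theta_0,\theta}\Big[\frac{\theta_0^2+|\theta|^2}{2}+\sum_{i\le n}\frac{\{y_i-f(x_i)\}^2}{2\sigma^2}\Big],\tag{11}$$
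and the minimum is attained at $f=f_W$. Use $-e^2/(2\sigma^2)\le-v_ie+\sigma^2v_i^2/2$ for each residual $e$. Since $v^T1=0$, we also have $v^Tf-|\theta|^2/2\le S_L/2$. Thus
$$\sum_{i\le n}u_if_W(x_{n+i})-Q\le-\sum_{i\le n}v_iy_i+\sigma^2|v|^2/2+S_L/2.$$
By (10) and $y_i=f_\alpha(x_i)+\nu v_{0i}$, the logarithm of the integral in the lemma is at most
$$-v^Tf_\alpha-\nu|v_0|^2/2+\nu|v-v_0|^2/2+L\eta n.$$
Here $|v-v_0|^2\le Ct^2n$. The function $f_\alpha$ is an $L^2$ limit of linear combinations of polynomials and atoms, so $v_2^Tf_\alpha=o(n)$, and hence $|(v-v_0)^Tf_\alpha|\le Ct^2n$. Finally, the law of large numbers and (3) give $v_0^Tf_\alpha+\nu|v_0|^2/2=nF+o(n)$. ∎

*Proof of Lemma 2.* Choose finitely many atoms $\psi_j$, with layers $\ell_j$, costs $J_j>0$ and coefficients $\vartheta_j\neq0$, such that $\tilde g=g-\sum_j\vartheta_j\psi_j$ satisfies
$$\|\tilde g_>\|^2\le\|g-f_\alpha\|^2+\nu\eta,\qquad V:=\sum_j|\vartheta_j|(J_j/\rho_{\ell_j})^{1/2}\le\|(f_\alpha)_>\|_{\mathcal D}.$$
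Put $\lambda_j=|\vartheta_j|/\{\alpha(\rho_{\ell_j}J_j)^{1/2}\}$. Then
$$\sum_j\frac{\lambda_jJ_j}{2}=\sum_j\frac{\vartheta_j^2}{2\alpha^2\lambda_j\rho_{\ell_j}}=\frac{V}{2\alpha}.\tag{12}$$

*A change of measure.* For each $j$, reserve $\lceil\lambda_jB^2\rceil$ units in layer $\ell_j$. Generate their preactivations by the construction in Lemma 4(c), which is defined for any $K$, but with
$$\xi\sim N\{\sqrt d\,(s,0,\beta),\ \operatorname{diag}(I_p,\tau I_{d-p},1)\},$$
where $(s,\beta,\tau)$ are the parameters of $\psi_j$. All other units keep standard normal weights. Call the resulting law of the preactivations $\tilde\Pi$.

Each reserved unit adds at most $dJ_j/2$ to the Kullback–Leibler divergence from the prior law. By (12), the total divergence $\mathrm{KL}$ is at most $nV/(2\alpha)+o(n)$. For every event $\mathcal E$,
$$\tilde\Pi(\mathcal E)\log\{1/\Pi(\mathcal E)\}\le \mathrm{KL}+\log2.\tag{13}$$
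Since $M$ is arbitrary in Lemma 5, (13) shows that each $K_\ell$ is regular in $\tilde\Pi$-probability.

By Lemma 4(c), a unit reserved for $\psi_j$ satisfies $|E\phi(z)-\psi_j|^2=o(n)$ and $E|\phi(z)|^2=O(n)$. The average $\bar\phi$ of $\phi(z)$ over these units therefore satisfies $|\bar\phi-\psi_j|^2=o(n)$. In the positive semidefinite order, their contribution to $K_{\ell_j}$ is at least
$$m^{-1}\lceil\lambda_jB^2\rceil\bar\phi\bar\phi^T=\alpha^2\lambda_j\psi_j\psi_j^T/n+o(1).\tag{14}$$

*Propagation.* Let $H_\ell^0$ be the features obtained by setting the outputs of all reserved units to zero. Put $\Xi_\ell=H_\ell-H_\ell^0$, and let $\mathsf P_\ell$ project onto the row space of $H_\ell^0$. We show by induction that, in $\tilde\Pi$-probability, $\|\Xi_\ell\|_F=O(1)$, the rows of $\Xi_\ell$ vanish uniformly, and
$$\|\Xi_\ell\mathsf P_\ell\|_F\to0,\qquad \Xi_\ell\Xi_\ell^T\succeq\frac{\alpha^2}{n}\sum_{j:\ell_j\le\ell}\lambda_jc_1^{2(\ell-\ell_j)}\psi_j\psi_j^T-o(1)I.\tag{15}$$
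All claims are trivial at $\ell=0$.

Ordinary units multiply the Frobenius and row norms by at most a constant. Reserved units add $O(B^2n/m)=O(1)$ to the squared Frobenius norm. Their preactivations are uniformly $O(\sqrt d)$, so they add $O(B^2d/m)=o(1)$ to each squared row norm. This proves the first two claims.

For an ordinary unit of layer $\ell+1$ with weights $w$, put
$$z^0=H_\ell^0w,\qquad e=\Xi_\ell(I-\mathsf P_\ell)w,\qquad\Delta=\phi(z^0+e)-\phi(z^0).$$
Given the earlier layers, $z^0$ and $e$ are independent. Replacing the ordinary columns of $\Xi_{\ell+1}$ by the corresponding $\Delta/\sqrt m$ changes it by $O(\|\Xi_\ell\mathsf P_\ell\|_F)=o(1)$ in Frobenius norm.

Let $t_i^2=\operatorname{var}e_i$. Then $\sum_it_i^2=O(1)$, while $t_i\to0$ and $\operatorname{var}z_i^0\to1$ uniformly. By (A4), $E(\Delta_i\mid z^0)$ has $L^2$ norm $O(t_i^{3/2})$, and $\operatorname{var}(\Delta_i\mid z^0)\le Ct_i^2$. Given all the vectors $z^0$, the columns are independent. Moreover $\mathsf P_{\ell+1}$ is then fixed, has rank at most $N$, and annihilates the reserved coordinates. After the replacement, therefore,
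$$E\|\Xi_{\ell+1}\mathsf P_{\ell+1}\|_F^2\le C\sum_it_i^3+C(N/m)\sum_it_i^2\to0.$$

Gaussian integration by parts gives $E\Delta e^T=D\operatorname{cov}e$, where $D=\operatorname{diag}\{E\phi'(z_i^0+e_i)\}=c_1I+o(1)$. Regressing $\Delta$ on $e$ yields
$$E\Delta\Delta^T\succeq D(\operatorname{cov}e)D=c_1^2\Xi_\ell\Xi_\ell^T+o(1).$$
The average of $\Delta\Delta^T$ over the ordinary units differs from its mean by $O(m^{-1/2})$, because $E|\Delta|^4=O(1)$. Adding (14) for the reserved units proves (15).

Minimizers in (11) have norm $O(\sqrt n)$, so deleting $\Xi_L\mathsf P_L$ from $H_L$ changes $Q$ by $o(n)$. The remaining Gram matrix is $H_L^0H_L^{0T}+\Xi_L(I-\mathsf P_L)\Xi_L^T$. From now on restrict matrices to the training inputs, and put $K^0=H_L^0H_L^{0T}$ and $\tilde y=y-\sum_j\vartheta_j\psi_j$. Fitting each $\vartheta_j\psi_j$ by its rank-one term in (15), and using (12), gives
$$Q\le q(K^0,\tilde y)+nV/(2\alpha)+o(n).\tag{16}$$

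*The remaining network.* We claim that, in probability over both the data and the weights,
$$q(K^0,\tilde y)\le n(\|\tilde g_>\|^2+\sigma_0^2)/(2\nu)+o(n).\tag{17}$$
Since $q(K^0,\cdot)^{1/2}$ is a norm bounded by $C|\cdot|$, we may assume that $\tilde g$ is a polynomial. In the odd case of (A5), all $b_\ell$ vanish and all atoms are odd, so we may take it odd.

Put $S=\bar K_L+11^T+\sigma^2I$ and $w=S^{-1}\tilde y$. Given $G$, the inputs have a uniformly random orientation. Therefore $E(\tilde y\tilde y^T\mid G)$ is $\sigma_0^2I$ plus a finite combination of the $U_j$, whose coefficients are the squared norms of the spherical harmonic components of $\tilde g$. We have $U_j\preceq2G^{\circ j}$ for $j\le k$, and $U_j\preceq2I$ for fixed $j>k$. By (A5), $E(\tilde y\tilde y^T\mid G)\preceq CS$, and so $E(ww^T\mid G)\preceq CI$.

Given $G$, the matrix $K^0$ is independent of $w$. The first bound in (6) holds for $K^0$, since the removed units form a fraction $O(1/n)=O(m^{-1/2})$ of each layer. Hence
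$$E\{|(K^0-\bar K_L)w|^2\mid G\}\le Cn^2/m=o(n).$$
Taking $\theta_0=1^Tw$ and $\theta=H_L^{0T}w$ in (11) now gives $q(K^0,\tilde y)\le q(\bar K_L,\tilde y)+o(n)$.

For the kernel $1+\sum_{j\le k}\kappa_j(x^Tx'/d)^j$, the polynomial $\tilde g_\le$ has squared reproducing kernel norm $O(d^k)=o(n)$. The last part of (4) therefore gives $q(\bar K_L,\tilde y)\le|\tilde y-\tilde g_\le|^2/(2\nu)+o(n)$. The law of large numbers proves (17).

By (16) and (17), the event $Q\le n\{F-V/(2\alpha)+3\eta/4\}$ has $\tilde\Pi$-probability tending to one. By (13), its prior probability is at least $\exp\{-nV/(2\alpha)-o(n)\}$. Integrating $e^{-Q}$ over this event proves the lemma. ∎

*Proof of Theorem 1.* Fix $t\in(0,1)$ and set $u_i=t\,\operatorname{sign}\{(\hat f-f_\alpha)(x_{n+i})\}$. Take $M>F+2$, and let $\Omega$ be the set in the proof of Lemma 1, on which $\Lambda=\Lambda_n+o(n)$. Since $\Lambda\le C(n+\operatorname{tr}K_L)$, we have $\Lambda_n=O(n)$. By Lemma 2,
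$$\int_\Omega e^{-Q-\Lambda}d\Pi\ge\exp(-\Lambda_n-nF-t^2n)\ge e^{-C_0n},$$
where $C_0$ does not depend on $M$ or $t$. Lemma 1 and Jensen's inequality give
$$\sum_{i=1}^nu_i\big[E\{f_W(x_{n+i})\mid\Omega,\text{data}\}-f_\alpha(x_{n+i})\big]\le Ct^2n.$$

By (11), $|f_W(x)|\le C\sqrt n\{1+|h_L(x)|\}$, and the last factor has a bounded prior second moment. Since $e^{-Q-\Lambda}\le1$, Cauchy–Schwarz shows that removing the conditioning on $\Omega$ changes each posterior mean by at most $C\sqrt n\,e^{(C_0-M/2)n}$. This tends to zero if we also take $M>2C_0$. Thus
$$n^{-1}\sum_{i>n}|\hat f(x_i)-f_\alpha(x_i)|\le Ct+o(1),$$
and $t$ is arbitrary. The claim for a single input follows from exchangeability of the test inputs. ∎

*Proof of Theorem 2.* The first-layer atoms show that $|c_1|^{L-1}\mathcal D_1\subset\mathcal D_L$. Conversely, all $b_\ell$ vanish. An atom of layer $\ell$ therefore equals the first-layer atom with $s'=a^{1/2}s$, $\beta'=0$ and $\tau'=1-a+a\tau$, where $a=c_1^{2(\ell-1)}$. Convexity of $\tau-1-\log\tau$ gives $J'\le aJ$. If $J'=0$ the atom is zero. Otherwise $|c_1|^{L-\ell}/\sqrt J\le|c_1|^{L-1}/\sqrt{J'}$, which gives the reverse inclusion.

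Next, $\kappa$ is the probability that generation $L$ of a branching process with generating function $R$ has more than $k$ members. Every individual has at least one child, so $\kappa$ is nondecreasing in $L$. The penalty level is therefore nondecreasing in $L$. Comparing the objectives at two minimizers shows that the residual norm is nondecreasing in the penalty level. ∎

*Proof of Theorem 3.* (i) For $j\ge2$, the $j$th Hermite coefficient of $\phi(\cdot+t)$ is a constant multiple of the $(j-2)$th derivative of the normal density at $t$. For even $j$ this derivative is, up to sign, the Fourier transform of a nonnegative function, so its modulus is largest at zero. Since $c_j=0$ for odd $j\ge3$, we obtain $|\langle\phi_>,\phi(\cdot+t)\rangle|\le\|\phi_>\|^2$.

Up to an affine function, an atom is $a^{1/2}|s|$ times a mixture of such translates, and $J\ge s^2$. Hence $\langle\phi_>,h\rangle\le c_1^{L-1}\|\phi_>\|^2$ for $h\in\mathcal D$. Letting $s\to\infty$ in the first layer, with $\beta=0$ and $\tau=1$, shows that $c_1^{L-1}\phi_>\in\mathcal D$. These two facts verify (3) for the stated function.

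(ii) If $L\ge2$, then $a_1>0$ and $b_1>0$. Letting $(s,\beta)$ tend to infinity along rays in the second layer shows that $\{(w^Tz+t)_+\}_>$ has finite $\mathcal D$-norm for all $w$ and $t$. These ridge functions span a dense subspace of $L^2(\gamma)$. For $f$ in that subspace, (2) gives
$$\|g-f_\alpha\|^2\le\|g-f\|^2+2\nu\|f_>\|_{\mathcal D}/\alpha,$$
which proves convergence. If $L=1$, then $b_0=0$ and every atom is a linear function plus an even function, so every member of $\mathcal D$ is even. ∎
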